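# Flows are not determined by their time-t maps, and every Polishable group is a group of self-similarities

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a subgroup of $\mathbb R^*$ is the group of self-similarities of an ergodic flow if and only if it is Polishable. Moreover, there is a single mixing transformation $R$ such that every Polishable group is realized by a flow whose time-$t$ maps, $t\neq0$, are all isomorphic to $R$. In particular there are non-isomorphic flows whose time-$t$ maps are isomorphic for every $t$. This answers a question of Ornstein.

## 1. Introduction

A flow $T=(T_t)_{t\in\mathbb R}$ is a continuous one-parameter group of automorphisms of a standard probability space. Maps are identified mod 0. For $s\in\mathbb R^*$ write $T\circ s=(T_{st})_{t\in\mathbb R}$, and put

$$I(T)=\{s\in\mathbb R^*: T\circ s\cong T\},\qquad E(T)=\{t\in\mathbb R^*:T_t\cong T_1\}.$$

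The group $I(T)$ is the *group of self-similarities* of $T$. Clearly $I(T)\subset E(T)$. We solve two problems.

**Ornstein's question.** Do the isomorphism classes of the maps $T_t$ determine the flow? Danilenko and Ryzhikov [DR], referring to [Th], state the following version as open: is there an ergodic flow with $E(T)=\mathbb R^*$ and $I(T)=\{1\}$? They also ask whether $\mathrm{Leb}(E(T))>0$ implies $I(T)\supset\mathbb R_+^*$.

The known results pointed towards rigidity (see the introduction of [DR]).

- For weakly mixing simple prime flows, $E(T)=I(T)$ (del Junco and Rudolph [JR]).
- For homogeneous flows, an uncountable $E(T)$ forces $I(T)\supset\mathbb R^*_+$ (Starkov).
- If $\mathrm{Leb}(E(T))>0$, then $T$ is mixing of all orders (Ryzhikov [Ry]).

Flows with $E(T)\ne I(T)$, including a weakly mixing one due to Tikhonov, appear in [DR].

**The realization problem.** Which subgroups of $\mathbb R^*$ equal $I(T)$ for an ergodic flow? This is described in [FKL] as one of the main problems of the subject.

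Frączek and Lemańczyk [FL] realized all countable subgroups. Flows with $I(T)$ uncountable and meager were constructed in [DR] and [Da]. A necessary condition was found in [DR, Proposition 1.3]: $I(T)$ is *Polishable*, meaning that it carries a Polish group topology for which the inclusion into $\mathbb R^*$ is continuous.

To my knowledge both problems have remained open.

**Theorem 1.** *There is a transformation $R$, with zero entropy and Lebesgue maximal spectral type, such that for every subgroup $H\le\mathbb R^*$ the following are equivalent.*

1. *$H$ is Polishable.*
2. *$H=I(T)$ for some ergodic flow $T$.*
3. *$H=I(T)$ for some flow $T$ with $T_t\cong R$ for all $t\ne0$.*

The case $H=\{1\}$ answers both questions about $E(T)$.

**Corollary 2.** *There is a mixing flow $T$ with $E(T)=\mathbb R^*$ and $I(T)=\{1\}$. The flows $T\circ s$, $s\in\mathbb R^*$, are pairwise non-isomorphic, although for every $t$ their time-$t$ maps are isomorphic.*

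**Corollary 3.** *The groups $I(T)$ have unbounded Borel rank. No Borel relation on the space of flows agrees with isomorphism on the class $\{T: T_t\cong R\text{ for all }t\neq0\}$.*

### The mechanism

We start from a unipotent flow $u_t$ commuting with a circle action $\zeta_t$, $t\in\mathbb R/\mathbb Z$. A third flow $\psi_c$ satisfies the Heisenberg relation $\psi_cu_t\psi_{-c}=u_t\zeta_{ct}$.

When $c$ is large, every conjugacy between the *flows* $u_t$ and $u_t\zeta_{ct}$ is large. A single time-$t$ map, however, depends only on $c$ modulo $1/t$. So the two *time-$t$ maps* are conjugate by some $\psi_{c'}$ with $|c'|\le1/|t|$.

We take infinitely many copies of $u$, with parameters $c_v$. We then build a compact group extension to which all bounded families of conjugacies lift, while certain unbounded families do not. The parameters are thus invisible to each time-$t$ map but visible to the flow, and we use them to encode an arbitrary Polishable group.

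The idea of destroying self-similarities of a unipotent flow by a compact extension comes from [DR, §2]. Cocycles obtained by summing coboundaries of almost invariant functions are classical. Describing subgroups by summability of characters is a familiar device in harmonic analysis (see [Bi]).

### Results used

Besides standard ergodic theory, the proof of Theorem 1 uses the following.

**(Ra)** [Ra] Let $\Gamma$ be a lattice in a connected Lie group $G$. A probability measure on $G/\Gamma$ that is invariant and ergodic under an Ad-unipotent one-parameter subgroup is concentrated on one orbit of its stabilizer in $G$.

**(Mo)** [Mo] Let $G$ be a connected Lie group and let $w\in\mathfrak g$ be ad-nilpotent. In a unitary representation of $G$, a vector fixed by $\exp(\mathbb Rw)$ is fixed by $\exp\mathfrak i$, where $\mathfrak i$ is the ideal generated by $[w,\mathfrak g]$.

**(Li)** [Li] A free probability-preserving $\mathbb R^d$-action has Rokhlin towers of shape $[0,n]^d$ and of measure arbitrarily close to 1, for every $n$.

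Throughout, $\|\cdot\|$ is the $L^2$ norm, and $|\alpha|_{\mathbb T}$ is the distance from $\alpha\in\mathbb R/\mathbb Z$ to $0$.

## 2. The building block

Let $G$ be the group of $5\times5$ matrices

$$\begin{pmatrix}1&q&z\\0&A&p\\0&0&1\end{pmatrix},\qquad A\in SL_3(\mathbb R),$$

with rows and columns numbered $0,\dots,4$. Let $\Gamma$ be the lattice of integer matrices in $G$. Let $Y=G/\Gamma$, with invariant probability measure $\mu$. The space $B=SL_3(\mathbb R)/SL_3(\mathbb Z)$ is a factor of $Y$.

In terms of matrix units $E_{ij}$,

$$\mathfrak g=\mathfrak{sl}_3\oplus P\oplus Q\oplus\mathbb RZ,$$

where $P=\langle E_{14},E_{24},E_{34}\rangle$, $Q=\langle E_{01},E_{02},E_{03}\rangle$ and $Z=E_{04}$. The four summands are pairwise non-isomorphic irreducible $\mathfrak{sl}_3$-modules, so each ideal is a sum of some of them. It follows that:

- $\mathfrak g$ is perfect with centre $\mathbb RZ$, and $\bar{\mathfrak g}=\mathfrak g/\mathbb RZ$ has trivial centre;
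- every proper ideal lies in the nilpotent ideal $P+Q+\mathbb RZ$;
- every ideal not contained in $\mathbb RZ$ contains $P$ or $Q$.

Put $U=E_{12}+E_{34}$ and

$$u_t=\exp(tU),\quad \psi_c=\exp(cE_{03}),\quad\zeta_t=\exp(tZ),\quad a_s=\mathrm{diag}(1,1,s^{-1},s,1)\quad(s\in\mathbb R^*).$$

Direct computation gives

$$\mathrm{Ad}(\psi_c)U=U+cZ,\qquad \mathrm{Ad}(a_s)U=sU,\qquad a_s\psi_ca_s^{-1}=\psi_{c/s}.\tag{1}$$

The element $\zeta_t$ acts trivially on $Y$ exactly when $t\in\mathbb Z$. Let $\bar Y$ be the quotient of $Y$ by this circle action. We regard functions on $B$ and $\bar Y$ as functions on $Y$.

The ideal generated by $[U,\mathfrak g]$ is $\mathfrak g$, so $u$ is ergodic on $Y$ by (Mo). Its eigenvalues form a countable set that is invariant under all dilations, by (1). Hence $u$ is weakly mixing, and so is each conjugate flow $u_t\zeta_{ct}$.

On $\bar Y$ the maps $u_t\psi_c$ form a faithful ergodic action of $\mathbb R^2$. Since $\mathbb R^2$ is abelian, this action is essentially free.

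Call an automorphism $\varphi$ of $(Y,\mu)$ *affine, with derivative* $\theta\in\mathrm{Aut}(\mathfrak g)$, if $\varphi\circ\exp w=\exp(\theta w)\circ\varphi$ for all $w\in\mathfrak g$. Then $\theta$ preserves the centre and the period of $\zeta$, so

$$\theta Z=\pm Z.\tag{2}$$

In particular $\varphi$ descends to $\bar Y$.

## 3. Test functions

**Lemma 4.** *There is an absolute constant $\rho<1$ with the following property. For all $\varepsilon,N>0$ there are $C>0$ and a real function $\xi$ on $\bar Y$, with $\int\xi=0$, $\|\xi\|=1$ and $|\xi|\le3$, such that:*

*(a) $\|\xi\circ u_t-\xi\|\le3|t|+\varepsilon$ for $|t|\le1$, and $\|\xi\circ\psi_c-\xi\|\le\varepsilon$ for $|c|\le N$.*

*(b) Suppose $\varphi$ is affine, its derivative satisfies $\theta U=\sigma U+cZ$, and $|\langle\xi\circ\varphi,\xi\rangle|>\rho$. Then $\sigma>0$, $|\log\sigma|<\varepsilon$ and $|c|<C/2$.*

*Proof.* We may assume $\varepsilon<1/10$. Let

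$$F(x)=\cos x+\cos(2x+\pi/4),\qquad \rho_0=\max_x\tfrac12|\cos x+\cos(2x+\pi/2)|.$$

Then $1/2\le\rho_0<1$. Put $\rho=(1+\rho_0)/2$.

*Construction.* By (Li), take a Rokhlin tower in $\bar Y$ for $(u_t\psi_c)$, of shape $[0,n]^2$ and measure greater than $1-1/n$. For $y=u_t\psi_cb$ in the tower, with $b$ in its base, put $b(y)=b$ and $\tau(y)=t$. Outside the tower put $b(y)=y$ and $\tau(y)=0$. Given a measurable $\kappa:\bar Y\to\mathbb R/2\pi\mathbb Z$, let

$$\Theta=\tau+\kappa\circ b,\qquad f_j=e^{ij\Theta}.$$

For every choice of $\kappa$,

$$\Theta\circ u_t\psi_c=\Theta+t\quad\text{outside a set of measure at most }(1+|t|+|c|)/n.\tag{3}$$

The orbits of $\exp P$ and $\exp Q$ in $\bar Y$ are three-dimensional tori. Let $\mathsf E_P,\mathsf E_Q$ be the averaging operators over them. Let $\kappa$ take independent uniform random values on the cells of a finite partition of $\bar Y$.

For $j\ne0$, the expectation of $\|\mathsf E_Pf_j\|^2$ is at most the probability that $b(y)$ and $b(y')$ lie in the same cell, where $y$ is random and $y'$ is uniform in its $P$-torus. As the partitions refine to points, this tends to the probability that $b(y)=b(y')$. That probability is zero, because a two-dimensional $\mathbb R^2$-orbit meets a three-dimensional torus in a null set. The same applies to $Q$. So we can fix $\kappa$ with

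$$\|\mathsf E_Pf_j\|,\ \|\mathsf E_Qf_j\|\le1/n\qquad(j=\pm1,\pm2).$$

Let $n\to\infty$. By (3), the spectral measure of $f_j$ under $u$ converges weakly to the point mass at $j$. In particular $\int f_j\to0$ for $j\neq0$. So $F(\Theta)$ has mean $o(1)$ and norm $1+o(1)$.

Let $\xi$ be $F(\Theta)$, centred and normalized. Since $|F|\le2$ and $|F'|\le3$, for large $n$ we have $|\xi|\le3$, property (a), and

$$\|\mathsf E_P\xi\|,\ \|\mathsf E_Q\xi\|\le1/2.\tag{4}$$

*Control of $\sigma$.* Suppose $\theta U=\sigma U+cZ$; then $\sigma\neq0$ by (2). On $\bar Y$ we have $\varphi u_t=u_{\sigma t}\varphi$. So the spectral measure of $f_j\circ\varphi$ is that of $f_j$ dilated by $\sigma$. For $j,l\in\{\pm1,\pm2\}$ it follows that

$$\langle f_j\circ\varphi,f_l\rangle=o(1)$$

uniformly over all $\varphi$ with $\sigma j/l\notin(e^{-\varepsilon},e^\varepsilon)$.

The number $\sigma$ is within a factor $e^{\varepsilon}$ of at most one of $\pm1,\pm2,\pm\frac12$. Expand $\langle F(\Theta)\circ\varphi,F(\Theta)\rangle$ and discard the $o(1)$ terms.

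- If $\sigma$ is near none of these numbers, nothing remains.
- If $\sigma$ is near $\pm2$ or $\pm\frac12$, two terms remain, each of modulus at most $1/4$.
- If $\sigma$ is near $-1$, what remains is $\int\frac12[\cos\alpha+\cos(2\alpha+\pi/2)]$, where $\alpha=\Theta\circ\varphi+\Theta$.

In each case the modulus is at most $\rho_0$. We can therefore fix $n$ so large that $|\langle\xi\circ\varphi,\xi\rangle|>\rho$ forces $\sigma>0$ and $|\log\sigma|<\varepsilon$.

*Control of $c$.* Now $\xi$ is fixed. If no $C$ works, there are affine maps $\varphi_m$ with $|\langle\xi\circ\varphi_m,\xi\rangle|>\rho$ and unbounded derivatives $\theta_m$.

The induced automorphisms $\bar\theta_m$ of $\bar{\mathfrak g}$ are also unbounded. Indeed, $\mathfrak g=[\mathfrak g,\mathfrak g]$, and $\theta_m[w,w']$ is a bilinear function of $\bar\theta_mw$ and $\bar\theta_mw'$.

Passing to a subsequence, we find $w_m\to0$ in $\bar{\mathfrak g}$ with $\bar\theta_mw_m\to w\ne0$. Since $\mathrm{ad}(\bar\theta_mw_m)$ is conjugate to $\mathrm{ad}(w_m)$, the element $w$ is ad-nilpotent. We may also assume that $\xi\circ\varphi_m^{-1}$ converges weakly to some $h$, with $\|h\|\le1$. The identity

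$$\xi\circ\varphi_m^{-1}\circ\exp(t\bar\theta_mw_m)=\xi\circ\exp(tw_m)\circ\varphi_m^{-1}$$

shows that $h$ is fixed by $\exp(\mathbb Rw)$. By (Mo) and the description of ideals, $h$ is fixed by $\exp P$ or by $\exp Q$. Then (4) gives $|\langle\xi,h\rangle|\le1/2$, whereas $|\langle\xi,h\rangle|\ge\rho>1/2$. This is a contradiction. ∎

**Lemma 5.** *For all $k\ge1$ and $\delta>0$ there is $\eta:B\to\{\pm1\}$ of mean zero such that $\|\eta\circ g-\eta\|\le\delta$ for $g=u_t$, $|t|\le k$, and for $g=a_s$, $1/k\le|s|\le k$.*

*Proof.* The diagonal flow $(a_{e^x})_{x\in\mathbb R}$ is mixing on $B$, hence essentially free on $B/\langle a_{-1}\rangle$. Take a tall Rokhlin tower there. Let $\eta_0$ be $1$ on its lower half and $-1$ on its upper half, and split the remainder equally. This gives the estimate for $a_s$.

The function $\eta=\eta_0\circ a_r$ satisfies the same estimate, and $\|\eta\circ u_t-\eta\|=\|\eta_0\circ u_{rt}-\eta_0\|$. Take $r>0$ small. ∎

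## 4. Construction of the flows

### 4.1 Data independent of $H$

Let $K=\mathbb Z_2^{\mathbb N}$, where $\mathbb Z_2$ is the group of 2-adic integers. It is the inverse limit of the finite groups $V_k=(\mathbb Z/2^k\mathbb Z)^k$, $k\geq1$. Let $(g_k)$ be a sequence in $K$ in which each standard basis vector occurs infinitely often. Partition $\mathbb N=\{1,2,\dots\}$ into infinite sets $N_1,N_2,\dots$

Apply Lemma 4 with $\varepsilon=2^{-k}$ and $N=ke^{k+2^k}$, obtaining $\xi_k$ and $C_k$. Choose an integer $M_k\ge k$ so large that

$$\|\xi_k\circ\psi_{\gamma C_k(1-1/\sigma)}a_\sigma-\xi_k\|\le2^{-k}\quad\text{if }\gamma\in\{0,1\},\ \sigma>0,\ |\log\sigma|\le2^{-M_k}.\tag{5}$$

Define the finite abelian 2-group

$$W_k=V_k\times\mathbb Z/2\mathbb Z\times(2^{-M_k}\mathbb Z/2^k\mathbb Z).$$

For $w=(v,\epsilon,x)\in W_k$, with $0\le x<2^k$, put

$$r_w=(-1)^\epsilon e^{-k-x},\qquad \xi_w=\xi_k\circ a_{r_w}.$$

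We make $V=\bigsqcup_k(V_k\sqcup W_k)$ into a locally finite graph. The set $\mathcal E_k$ of edges of level $k$ consists of:

- an edge from each $(v,\epsilon,x)\in W_k$ to $v\in V_k$;
- for $k\ge3$, an edge from each $v\in V_k$ to its image in $V_{k-1}$;
- for $k\ge3$, an edge from each $v\in V_k$ to the image of $v+g_k$ in $V_{k-2}$.

Vertices of $W_k$ have degree 1. All vertices of $V_k$ have the same degree $\Delta_k$. By taking the $M_k$ large enough, we arrange that $1<\Delta_1<\Delta_2<\cdots$.

Finally, let $\eta_k$ be given by Lemma 5 with $\delta=2^{-k}/|\mathcal E_k|$. On $\mathbf Y=(Y,\mu)^V$ define

$$D_k(y)=\sum_{\{v,w\}\in\mathcal E_k}\eta_k(y_v)\eta_k(y_w),\qquad \Xi_k(y)=|W_k|^{-1/2}\sum_{w\in W_k}\xi_w(y_w).$$

### 4.2 Lifting

Let $\mathcal G$ be the set of $g\in\mathrm{Aut}(\mathbf Y)$ for which all the series

$$\beta_0(g)=\sum_{k\ge1}(D_k\circ g-D_k),\qquad\beta_j(g)=\sum_{k\in N_j}(\Xi_k\circ g-\Xi_k)\quad(j\ge1)$$

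converge in $L^2$. Then $\mathcal G$ is a group, and $\beta=(\beta_j)_{j\ge0}$ satisfies $\beta(gg')=\beta(g)\circ g'+\beta(g')$. Hence $\mathcal G$ acts on

$$X=\mathbf Y\times(\mathbb R/2\pi\mathbb Z)^{\{0,1,2,\dots\}}$$

by the measure-preserving maps $\hat g(y,z)=(gy,z+\beta(g)(y))$.

**Lemma 6.** *Let $\pi$ be a graph automorphism preserving every $V_k$ and $W_k$. Let the elements $\varphi_v\in G$, $v\in V$, all act on $B$ as one fixed $a_s$ or as one fixed $u_t$. Define $g$ by $(gy)_{\pi v}=\varphi_vy_v$. Then $g\in\mathcal G$, provided that for every $j\ge1$*

$$\sum_{k\in N_j}\frac1{|W_k|}\sum_{w\in W_k}\|\xi_{\pi w}\circ\varphi_w-\xi_w\|^2<\infty.\tag{6}$$

*Proof.* For large $k$ we have $\|D_k\circ g-D_k\|\le2^{1-k}$, so $\beta_0(g)$ converges. For $j\ge1$, $\beta_j(g)$ is a series of independent centred variables, and (6) is the sum of their variances. ∎

### 4.3 The flows $T^\chi$

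Identify $\mathbb R^*$ with $\mathbb Z/2\mathbb Z\times\mathbb R$ by $s=(-1)^\epsilon e^x$. The group

$$V_k\times\mathbb Z/2\mathbb Z\times\mathbb R/2^k\mathbb Z$$

is a quotient of $K\times\mathbb R^*$ and contains $W_k$.

A continuous character $K\times\mathbb R^*\to\mathbb R/\mathbb Z$ restricts on the $\mathbb R$ factor to $x\mapsto\ell x$. We call $\ell$ its *slope*. The character is *$k$-admissible* if it factors through the quotient above and $|\ell|\le1$.

Let $\chi=(\chi_k)$ be a sequence in which $\chi_k$ is $k$-admissible. For $w\in W_k$ put

$$\gamma(w)=\mathbf 1_{[1/2,1)}(\chi_k(w)),\qquad c_w=\gamma(w)C_kr_w.$$

For $v\in V_k$ put $c_v=0$.

The values of $\chi_k$ on $W_k$ are uniformly distributed on a cyclic subgroup of $\mathbb R/\mathbb Z$ whose order is a power of 2. Consequently, for every $\tau\in W_k$,

$$\frac{\#\{w\in W_k:\gamma(w+\tau)\ne\gamma(w)\}}{|W_k|}=2|\chi_k(\tau)|_{\mathbb T}.\tag{7}$$

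Define a flow on $\mathbf Y$ by $(S^\chi_ty)_v=u_t\zeta_{c_vt}\,y_v$. For $w\in W_k$ and $|t|\le k$, Lemma 4(a) gives

$$\|\xi_w\circ u_t\zeta_{c_wt}-\xi_w\|\le3ke^{-k}+2^{-k}.$$

So $S_t^\chi\in\mathcal G$, and the series $\beta_j(S^\chi_t)$ converge locally uniformly in $t$. Thus

$$T^\chi_t=\widehat{S^\chi_t}$$

defines a flow on $X$. We write $T^0$ when all $\chi_k$ are zero.

**Proposition 7.** *$T^\chi_t\cong T^0_t$ for every $\chi$ and every $t\ne0$.*

*Proof.* Choose $c'_v\in c_v+t^{-1}\mathbb Z$ with $|c'_v|\le1/|t|$. Then $\zeta_{c'_vt}=\zeta_{c_vt}$ on $Y$. By (1), the product map $g=(\psi_{c'_v})_{v\in V}$ satisfies $gS^0_tg^{-1}=S^\chi_t$.

If $w\in W_k$ and $k\ge1/|t|$, then $|c'_w/r_w|\le ke^{k+2^k}$. Therefore

$$\|\xi_w\circ\psi_{c'_w}-\xi_w\|=\|\xi_k\circ\psi_{c'_w/r_w}-\xi_k\|\le2^{-k}.$$

By Lemma 6, $g\in\mathcal G$. Hence $\hat gT^0_t\hat g^{-1}=T_t^\chi$. ∎

The main work is to compute the self-similarities of these flows.

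**Proposition 8.** *The flow $T^\chi$ is ergodic. A number $s\in\mathbb R^*$ belongs to $I(T^\chi)$ if and only if there is $m\in K$ such that*

$$\sum_{k\in N_j}|\chi_k(m,s)|_{\mathbb T}<\infty\quad\text{for every }j\ge1.\tag{8}$$

We prove sufficiency now, ergodicity in §5, and necessity in §6.

Given $m\in K$ and $s=(-1)^\epsilon e^x$, choose $x_k\in2^{-M_k}\mathbb Z$ with $|x-x_k|\le2^{-M_k}$. Let $\tau_k\in W_k$ be the image of $(m,\epsilon,x_k)$. Then

$$|\chi_k(\tau_k)-\chi_k(m,s)|_{\mathbb T}\le2^{-k}.\tag{9}$$

*Proof of sufficiency.* Assume (8). Let $\pi$ act by translation by $m$ on each $V_k$ and by $\tau_k$ on each $W_k$. This is a graph automorphism. Put

$$\varphi_v=\psi_{c_{\pi v}-c_v/s}\,a_s,\qquad(gy)_{\pi v}=\varphi_vy_v.$$

By (1), $\mathrm{Ad}(\varphi_v)(U+c_vZ)=s(U+c_{\pi v}Z)$. Hence $gS^\chi_tg^{-1}=S^\chi_{st}$ for all $t$, and it suffices to check (6).

Suppose that $w\in W_k$, that $\gamma(\pi w)=\gamma(w)$, and that adding $x_k$ keeps the last coordinate of $w$ in $[0,2^k)$. Then $\sigma:=sr_{\pi w}/r_w=e^{x-x_k}$, and

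$$a_{r_{\pi w}}\varphi_wa_{r_w}^{-1}=\psi_{\gamma(w)C_k(1-1/\sigma)}\,a_\sigma.$$

By (5), $\|\xi_{\pi w}\circ\varphi_w-\xi_w\|\le2^{-k}$.

By (7) and (9), the remaining $w$ form a proportion at most $2|\chi_k(m,s)|_{\mathbb T}+O_s(2^{-k})$ of $W_k$. For each of them the squared norm in (6) is at most 4. So (8) implies (6). ∎

## 5. Rigidity

### 5.1 A resampling lemma

Let $S$ be a product flow on $\Omega=\prod_{v\in V}\Omega_v$. Assume that one factor $\Omega_{v_0}$ is ergodic and all the others are weakly mixing.

Consider a countable family of bounded real functions on $\Omega$, called *terms*. Each term has an assigned *support*, a subset of $V$ with one or two elements, and depends only on those coordinates. Assume each $v$ lies in the supports of only finitely many terms. Let $f_A$ be the sum of the terms with support exactly $A$. Let $F_n$ be the partial sums over an increasing, exhausting sequence of finite sets of terms.

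For a function of two variables put

$$\square f=f(a,b)-f(a',b)-f(a,b')+f(a',b'),$$

where the four variables are independent.

**Lemma 9.** *Suppose that $h$ is measurable, $|h|=1$, and for every $t$*

$$h\circ S_t/h=\lim_n\exp i(F_n\circ S_t-F_n)\quad\text{in measure}.$$

*(i) For every $\delta>0$, only finitely many pairs $A$ satisfy $\|e^{i\square f_A}-1\|>\delta$.*

*(ii) If all supports are singletons and $\|f_{\{v\}}\|_\infty\to0$ as $v\to\infty$, then $\sum_v\mathrm{Var}f_{\{v\}}<\infty$.*

*Proof.* Let $A\subset V\setminus\{v_0\}$ be finite. Let $\omega^A$ be obtained from $\omega$ by independently resampling the coordinates in $A$. Let $f^A$ be the sum of the terms whose supports meet $A$, and put $h_A=he^{-if^A}$.

The function $h_A\circ S_t/h_A$ does not depend on the coordinates in $A$. Hence $h_A(\omega^A)/h_A(\omega)$ is invariant under the ergodic flow on $\Omega\times\prod_{v\in A}\Omega_v$, so it is a constant of modulus 1. Its integral is the squared norm of a conditional expectation of $h_A$, which is nonnegative. So the constant is 1. We have shown that

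$$h=e^{if^A}h_A,\quad\text{where $h_A$ does not depend on the coordinates in $A$}.\tag{10}$$

Fix $0<\delta<1$. Approximating $h$ by a function of finitely many coordinates, we find a finite $A_0\ni v_0$ such that

$$\|h(\omega^A)-h(\omega)\|\le\delta/2\quad\text{for every finite $A$ disjoint from $A_0$}.\tag{11}$$

If $A=\{v,w\}$ is disjoint from $A_0$, then (10) gives

$$e^{i\square f_A}=\frac{h(\omega)\,h(\omega^{\{v,w\}})}{h(\omega^{\{v\}})\,h(\omega^{\{w\}})}.$$

By (11) this is within $\delta$ of 1. Only finitely many supports meet $A_0$, so (i) follows.

In case (ii), (10) and (11) give

$$2-2\prod_{v\in A}\Big|\int e^{if_{\{v\}}}\Big|^2\le\delta^2/4$$

for all finite $A$ disjoint from $A_0$. Thus $\sum_v(1-|\int e^{if_{\{v\}}}|^2)<\infty$. If $|f|\le1/2$ and $f'$ is an independent copy of $f$, then

$$1-\Big|\int e^{if}\Big|^2=\int(1-\cos(f-f'))\ge\tfrac23\mathrm{Var}f.$$

This proves (ii). ∎

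We will apply (i) through the following observation. If $\eta,\eta'$ are $\pm1$-valued with mean zero, then $\square(\eta\otimes\eta')$ has absolute value $4$ with probability $1/4$ and is zero otherwise. Hence, for an integer $n\neq0$,

$$\|e^{in\square(\eta\otimes\eta')}-1\|=\tfrac12|e^{4in}-1|>0.\tag{12}$$

This value does not depend on $\eta,\eta'$.

From now on fix $\chi$, and write $S=S^\chi$ and $T=T^\chi$. The symbol $\mathbf n=(n_0,n_1,\dots)$ denotes a finitely supported integer sequence.

**Lemma 10.** *If $\mathbf n\ne0$, there is no measurable $h$ on $\mathbf Y$ with $|h|=1$ and $h\circ S_t/h=e^{i\mathbf n\cdot\beta(S_t)}$ for all $t$. The same holds if one coordinate flow of $\mathbf Y$ is replaced by an ergodic extension. In particular, $T$ is ergodic.*

*Proof.* Suppose $h$ exists. Lemma 9(i) and (12) force $n_0=0$. Lemma 9(ii) then gives $\sum_{j\ge1}\sum_{k\in N_j}n_j^2<\infty$, so $\mathbf n=0$. The last assertion is the usual ergodicity criterion for compact abelian group extensions. ∎

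### 5.2 The coordinates are intrinsic

**Lemma 11.** *Let $U'=s(U+cZ)$ with $s\ne0$. Let $p:X\to Y$ be measure preserving, with $p\circ T_t=\exp(tU')\circ p$ for all $t$. Then $p(y,z)=\varphi(y_{v_0})$ for some $v_0\in V$ and some map $\varphi$. Moreover, there is $\theta\in\mathrm{Aut}(\mathfrak g)$ with $\theta(U+c_{v_0}Z)=U'$ and $\varphi\circ\exp w=\exp(\theta w)\circ\varphi$ for all $w\in\mathfrak g$.*

*Proof.* Let $\lambda$ be the law of $(y,p(y,z))$ on $\mathbf Y\times Y$. It is ergodic. For finite $A\subset V$, let $\lambda_A$ be its projection to $Y^A\times Y$, and let $\mathfrak h_A\subset\mathfrak g^A\oplus\mathfrak g$ be the Lie algebra of the stabilizer of $\lambda_A$.

By (Ra), $\lambda_A$ is concentrated on one orbit of its stabilizer. Both marginals are Haar measures, so $\mathfrak h_A$ projects onto $\mathfrak g^A$ and onto $\mathfrak g$. Hence $\{w:(0,w)\in\mathfrak h_A\}$ is an ideal of $\mathfrak g$.

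If $A\subset A'$, then $\mathfrak h_{A'}$ projects into $\mathfrak h_A$. So these ideals decrease as $A$ grows, and they equal a fixed ideal $\mathfrak i$ for all $A$ containing some finite set $A_1$. The measure $\lambda$ is invariant under $\exp\mathfrak i$ acting on the last coordinate.

*Step 1: $\mathfrak i\subset\mathbb RZ$.* Otherwise $\mathfrak i$ contains $w=E_{14}$ or $w=E_{02}$. Both commute with $U'$. Fix $g\in\exp(\mathbb Rw)$. Then $(y,p)$ and $(y,g\circ p)$ are factor maps from $X$ onto the same flow $(\mathbf Y\times Y,\lambda)$.

A typical ergodic component of the relatively independent joining over these two maps is a self-joining of $X$ on which $y'=y$ and $p(y',z')=gp(y,z)$. On it, $z'-z$ is invariant and hence constant. So there is $z_g$ with

$$gp(y,z)=p(y,z+z_g).$$

The fibre group is compact. Therefore $\{f\circ g:g\in\exp(\mathbb Rw)\}$ is precompact for every $f\in L^2(Y)$, and the flow $\exp(tw)$ on $Y$ has discrete spectrum. But diagonal matrices conjugate this flow to all its rescalings, so its only eigenvalue is 0. It therefore acts trivially, which is impossible because $\Gamma$ is discrete.

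*Step 2: only one coordinate is coupled to $p$.* By Step 1, for $A\supset A_1$ the algebra $\mathfrak h_A$ defines a surjective homomorphism $\mathfrak g^A\to\bar{\mathfrak g}$. The images of the summands $\mathfrak g_v$ are commuting perfect ideals. Hence exactly one of them, with $v=v(A)$, is $\bar{\mathfrak g}$, and the others are zero.

If $v\ne v(A)$, each element of $\mathfrak g_v$ is paired in $\mathfrak h_A$ with a multiple of $Z$. Taking brackets gives $\mathfrak g_v\oplus0\subset\mathfrak h_A$. Since $\mathfrak h_A$ projects into $\mathfrak h_{A_1}$, it follows that $v(A)=v(A_1)=:v_0$.

Thus $\lambda$ is invariant under $G$ acting on any coordinate $v\ne v_0$. Consequently

$$\lambda=\lambda_{\{v_0\}}\otimes\mu^{V\setminus\{v_0\}}.\tag{13}$$

*Step 3: $p$ does not depend on $z$.* Let $\mathcal F$ be the invariant $\sigma$-algebra on $X$ generated by $y$ and $p$. For $\mathbf n\ne0$, the function $e^{-i\mathbf n\cdot z}\,\mathsf E(e^{i\mathbf n\cdot z}\mid\mathcal F)$ is $T$-invariant, hence constant.

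If this constant were nonzero, $e^{i\mathbf n\cdot z}$ would be $\mathcal F$-measurable. It would then give a function $h$ on the product system (13) of the kind excluded by Lemma 10. So the constant is zero for every $\mathbf n\ne0$. Fourier expansion in $z$ now shows that $\mathcal F$ is generated by $y$.

Thus $p$ is a function of $y$, and by (13) it equals $\varphi(y_{v_0})$ for some $\varphi$. Since $\lambda_{\{v_0\}}$ is a graph measure, $\mathfrak h_{\{v_0\}}$ contains no nonzero element $(0,w)$. It projects onto both summands, so it is the graph of an automorphism $\theta$. It contains $(U+c_{v_0}Z,U')$, and the remaining assertions follow. ∎

## 6. Necessity in Proposition 8

Let $\Phi\in\mathrm{Aut}(X)$ satisfy $\Phi T_t=T_{st}\Phi$ for all $t$.

*Step 1: the form of $\Phi$.* Apply Lemma 11 to each $Y$-coordinate of $\Phi$ and of $\Phi^{-1}$. Both maps descend to $\mathbf Y$, and each of their coordinates depends on a single input coordinate. The induced maps are mutually inverse. So the map $\bar\Phi$ induced by $\Phi$ has the form

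$$(\bar\Phi y)_{\pi v}=\varphi_v(y_v).$$

Here $\pi$ is a permutation of $V$, and $\varphi_v$ is an affine automorphism whose derivative satisfies

$$\theta_v(U+c_vZ)=s(U+c_{\pi v}Z).\tag{14}$$

Fix $j\ge0$ and expand $e^{iz_j}\circ\Phi=\sum_{\mathbf n}h_{\mathbf n}(y)e^{i\mathbf n\cdot z}$. Comparing coefficients in the conjugacy equation gives

$$h_{\mathbf n}\circ S_t=h_{\mathbf n}\cdot\exp i\big(\beta_j(S_{st})\circ\bar\Phi-\mathbf n\cdot\beta(S_t)\big).\tag{15}$$

Each $|h_{\mathbf n}|$ is constant by ergodicity. Choose $\mathbf n$, depending on $j$, with $h_{\mathbf n}\ne0$.

Since $S_{st}\bar\Phi=\bar\Phi S_t$, Lemma 9 applies to (15). The terms are of two kinds:

- the summands of the functions $D_k$ (if $j=0$) or $\Xi_k$, $k\in N_j$ (if $j\geq1$), composed with $\bar\Phi$;
- the summands of $-n_0D_k$, and of $-n_l\Xi_k$ for $k\in N_l$, $l\ge1$.

*Step 2: $\pi$ is eventually a translation.* Take $j=0$. Suppose that $\{\pi v,\pi w\}\in\mathcal E_k$ but $\{v,w\}$ is not an edge. Then

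$$f_{\{v,w\}}=(\eta_k\circ\varphi_v)\otimes(\eta_k\circ\varphi_w).$$

By Lemma 9(i) and (12), this happens for only finitely many pairs in total. The same argument applies to $\Phi^{-1}$. So for all but finitely many $v$, the permutation $\pi$ maps the neighbours of $v$ onto the neighbours of $\pi v$.

The finite sets $V_k$ are distinguished by degree, so $\pi V_k=V_k$ for large $k$. The edges from $V_k$ to $V_{k-1}$ show that these permutations are eventually compatible with the projections. They therefore define a homeomorphism $\pi_\infty$ of $K$.

The edges from $V_k$ to $V_{k-2}$ show that, for large $k$ and all $a\in K$, the elements $\pi_\infty(a+g_k)$ and $\pi_\infty(a)+g_k$ agree in $V_{k-2}$. Each basis vector occurs as $g_k$ infinitely often, so $\pi_\infty$ commutes with translation by every basis vector. These vectors generate a dense subgroup. Hence $\pi_\infty$ is translation by some $m\in K$.

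For large $k$ it follows that $\pi W_k=W_k$, and that $\pi$ adds $m$ to the $V_k$-coordinate of each $w\in W_k$.

*Step 3: most correlations are large.* For such $k$, call $w\in W_k$ *good* if $|\langle\xi_{\pi w}\circ\varphi_w,\xi_w\rangle|>\rho$. Let $q_k$ be the proportion of elements of $W_k$ that are not good.

Take $j\ge1$ in (15). Lemma 9(i) and (12) give $n_0=0$. So all supports are singletons. The sup norms of the terms tend to zero, since $|\xi_w|\le3$ and $|W_k|\to\infty$.

For large $k\in N_j$ and $w\in W_k$,

$$f_{\{w\}}=|W_k|^{-1/2}(\xi_{\pi w}\circ\varphi_w-n_j\xi_w).$$

If $w$ is not good, this has variance at least $(1-\rho^2)/|W_k|$, whatever the value of $n_j$. Lemma 9(ii) yields

$$\sum_{k\in N_j,\ k\text{ large}}q_k<\infty.\tag{16}$$

*Step 4: reading off the characters.* Let $w\in W_k$ be good. Put

$$\tilde\varphi=a_{r_{\pi w}}\varphi_wa_{r_w}^{-1},\qquad\sigma=sr_{\pi w}/r_w.$$

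Then $|\langle\xi_k\circ\tilde\varphi,\xi_k\rangle|>\rho$. By (1) and (14), the derivative $\tilde\theta$ of $\tilde\varphi$ sends $U+\gamma(w)C_kZ$ to $\sigma(U+\gamma(\pi w)C_kZ)$. Using (2),

$$\tilde\theta U=\sigma U+\big(\sigma\gamma(\pi w)\mp\gamma(w)\big)C_kZ.$$

Lemma 4(b) gives

$$\sigma>0,\qquad|\log\sigma|<2^{-k},\qquad|\sigma\gamma(\pi w)\mp\gamma(w)|<1/2.$$

Since $\sigma>1/2$, the last inequality forces $\gamma(\pi w)=\gamma(w)$.

Write $s=(-1)^\epsilon e^x$. By the definition of $r_w$, we have $\pi w=w+(m,\epsilon,x-\log\sigma)$. Let $\tau_k$ be as in (9). Then $\chi_k(\pi w)$ and $\chi_k(w+\tau_k)$ differ by at most $2^{1-k}$, and they are equal if $\chi_k$ has slope zero.

If the slope is nonzero, $\chi_k(W_k)$ has order at least $2^{M_k}\ge2^k$. In that case $\chi_k(w+\tau_k)$ lies within $2^{1-k}$ of $\{0,1/2\}$ for only a proportion $O(2^{-k})$ of the $w$.

In both cases, therefore,

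$$\gamma(w+\tau_k)=\gamma(\pi w)=\gamma(w)$$

outside a proportion $q_k+O(2^{-k})$ of $W_k$. By (7) and (9),

$$2|\chi_k(m,s)|_{\mathbb T}\le q_k+O(2^{-k}).$$

Together with (16), this proves (8) and completes the proof of Proposition 8. ∎

## 7. Encoding Polishable groups

**Proposition 12.** *Let $H\le\mathbb R^*$ be Polishable. There are countably many sequences $(\alpha_{j,l})_{l\geq1}$ of characters of $K\times\mathbb R^*$, with dyadic rational slopes in $[-1,1]$, such that*

$$H=\Big\{s:\ \exists m\in K\ \ \forall j\ \ \sum_l|\alpha_{j,l}(m,s)|_{\mathbb T}<\infty\Big\}.$$

*Proof.* The abelian Polish group $H$ has a complete compatible invariant metric $d$. Adding $\big|\log|g/g'|\big|$ to it, we may assume that $d(g,1)\ge\big|\log|g|\big|$.

Let $O_1=H$, and for $n\ge2$ let $O_n=\{g\in H:g>0,\ d(g,1)<4^{-n}\}$. These are open neighbourhoods of 1. Choose a sequence $(h_{n,j})_{j\ge1}$ dense in $O_n$.

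Label the coordinates of $m\in K$ as $m_{n,j}$ and $b_n$, where $n,j\ge1$. For $a\in\mathbb Z_2$, the quotient $a/2^l$ is a well-defined element of $\mathbb R/\mathbb Z$. Put

$$\nu_n(a)=\sum_{l>n}2^l\,|a/4^l|_{\mathbb T}.$$

Consider the following conditions on $(m,s)$, with one condition (B$_n$) for each $n\geq1$:

$$\sum_{n,j}\nu_n(m_{n,j})<\infty,\tag{A}$$

$$\sum_{J\geq1}2^J\Big|2^{-J}\Big(b_n-\sum_{q\le n,\ j\le J}m_{q,j}\big\lfloor8^n\log|h_{q,j}|\big\rfloor\Big)\Big|_{\mathbb T}<\infty,\tag{B$_n$}$$

$$\sum_{n\geq1}2^n\,\big|2^{-n}\log|s|-b_n/16^n\big|_{\mathbb T}<\infty,\tag{C}$$

$$\sum_{J\geq1}\Big|\tfrac12\Big(\mathbf 1_{s<0}-\sum_{j\le J}m_{1,j}\mathbf 1_{h_{1,j}<0}\Big)\Big|_{\mathbb T}<\infty.\tag{D}$$

Integer weights amount to repeating characters, so each condition has the required form. We show that the conditions can be satisfied exactly when $s\in H$.

*Suppose $s\in H$.* By density we can choose $j_1,j_2,\dots$ successively so that

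$$s\,(h_{1,j_1}\cdots h_{n,j_n})^{-1}\in O_{n+1}\quad\text{for all }n.$$

Put $m_{n,j}=\mathbf 1_{j=j_n}$ and $b_n=\sum_{q\le n}\lfloor8^n\log|h_{q,j_q}|\rfloor$.

Condition (A) holds because $\nu_n(0)=0$ and $\nu_n(1)=2^{-n}$. The terms of (B$_n$) and (D) are eventually zero. Condition (C) holds because

$$\big|\log|s|-b_n/8^n\big|\le4^{-n-1}+n8^{-n}.$$

*Suppose $(m,s)$ satisfies the conditions.* We first show that

$$\nu_n(a)\le1\ \Longrightarrow\ a\in\mathbb Z\ \text{ and }\ \nu_n(a)=2^{-n}|a|.\tag{17}$$

Let $e_l$ be a residue of $a$ modulo $4^l$ of least absolute value. Then $\nu_n(a)=\sum_{l>n}2^{-l}|e_l|$. If this is at most 1, then for $l>n\ge1$ we have $|e_{l+1}-e_l|\le3\cdot2^l<4^l$. So these residues are all equal, which proves (17).

Applying (17) with a larger index shows that $\nu_n(a)<\infty$ already implies $a\in\mathbb Z$. Hence (A) implies that all $m_{n,j}$ are integers and that

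$$\sum_{n,j}2^{-n}|m_{n,j}|<\infty.$$

In particular each row $(m_{n,j})_j$ is finitely supported, and $\sum_j|m_{n,j}|=O(2^n)$.

Put $s_n=\prod_jh_{n,j}^{m_{n,j}}\in H$. For $n\ge2$ we have $s_n>0$ and $d(s_n,1)=O(2^{-n})$. By completeness, $s'=\prod_ns_n$ converges in $H$.

By (B$_n$), the 2-adic integer

$$b_n-\sum_{q\le n}\sum_jm_{q,j}\big\lfloor8^n\log|h_{q,j}|\big\rfloor$$

is divisible by $2^J$ for all large $J$, so it is zero. Thus $b_n\in\mathbb Z$ and

$$b_n/8^n=\log|s_1\cdots s_n|+O(4^{-n})\longrightarrow\log|s'|.$$

For large $n$, the $n$-th term of (C) therefore equals $\big|\log|s|-b_n/8^n\big|$. So $|s|=|s'|$. By (D), $s$ has the sign of $s_1$, which is the sign of $s'$. Hence $s=s'\in H$. ∎

## 8. Proofs of the main results

*Proof of Theorem 1.* Put $R=T^0_1$. By Proposition 8, $T^0$ is ergodic and $I(T^0)=\mathbb R^*$. Together with Proposition 7 this gives

$$T^\chi_t\cong T^0_t\cong R\qquad\text{for all }\chi\text{ and all }t\ne0.\tag{18}$$

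The maximal spectral type of $T^0$ on the mean-zero functions has no atom at 0 and is quasi-invariant under all dilations. It is therefore equivalent to Lebesgue measure. So $R$ has Lebesgue maximal spectral type and is mixing. Its entropy is zero, because it is a compact group extension of a countable product of unipotent translations.

(3)⇒(2) holds because $R$ is ergodic.

(2)⇒(1) is [DR, Proposition 1.3]. Indeed, $I(T)$ is a continuous homomorphic image of the closed subgroup $\{(\Phi,s):\Phi T_t=T_{st}\Phi\ \text{for all }t\}$ of $\mathrm{Aut}(X)\times\mathbb R^*$.

(1)⇒(3). Take the characters $\alpha_{j,l}$ from Proposition 12. Each is $k$-admissible for all large $k$. For each $j$, choose $k(j,1)<k(j,2)<\cdots$ in $N_j$ such that $\alpha_{j,l}$ is $k(j,l)$-admissible. Put $\chi_{k(j,l)}=\alpha_{j,l}$, and put $\chi_k=0$ for all other $k$. Propositions 8 and 12 give $I(T^\chi)=H$, and (18) completes the proof. ∎

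*Proof of Corollary 2.* Apply Theorem 1(3) to $H=\{1\}$. The resulting flow is mixing because its time-one map is. If $T\circ s\cong T\circ s'$, then $s/s'\in I(T)$, so $s=s'$. On the other hand, $(T\circ s)_t\cong R$ for all $s,t\ne0$. ∎

*Proof of Corollary 3.* Hjorth [Hj] proved that every uncountable abelian Polish group has Polishable subgroups of arbitrarily high Borel rank. With Theorem 1, this gives the first assertion.

Give the space of flows its usual Polish topology of locally uniform weak convergence. Suppose a Borel relation agreed with isomorphism on the stated class. For $T$ in that class, $I(T)$ would be the preimage of this relation under the continuous map $s\mapsto(T,T\circ s)$. By Theorem 1(3), the Borel ranks of all Polishable subgroups of $\mathbb R^*$ would then be bounded, contradicting Hjorth's theorem. ∎
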